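\documentclass[seceqn,secthm]{elsart}
\usepackage{amssymb}\usepackage{amsmath}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ve}{\mathbf e}
\newcommand{\vn}{\mathbf n}

\begin{document}

\begin{frontmatter}
\title{Absence of Floquet Bound States and Complete Ionization of One-Electron Molecules in Laser Fields of Arbitrary Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an electron that is bound to an arbitrary configuration of fixed nuclei and driven by a monochromatic electric field. We prove that there are no Floquet bound states, whatever the nonzero amplitude, the frequency, and the polarization of the field. Consequently every state leaves every bounded region in the time mean. The potential only has to be harmonic near infinity, with positive total charge; inside a ball it may be rough, and no symmetry or dilation analyticity is assumed. Fields with finitely many harmonics are also covered, provided that the highest harmonic is not circularly polarized. We show that a bound state would extend analytically to tubes over light cones, where the Schr\"odinger equation can be solved in complex time. The Phragm\'en-Lindel\"of principle then forces it to vanish.
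\end{abstract}
\end{frontmatter}

\section{Introduction}

Consider an electron in $\mathbb R^3$ that is attracted by finitely many fixed nuclei and driven by a homogeneous time-periodic electric field $\mathcal E(t)$ with zero mean. In suitable units its wave function obeys the equation
\begin{equation}\label{schr}
i\partial_t\Psi=\bigl(-\Delta+V(y)+\mathcal E(t)\cdot y\bigr)\Psi,
\end{equation}
where $V(y)=-\sum_j Z_j|y-R_j|^{-1}$. A Floquet bound state is a nonzero square integrable solution that returns to itself, up to a phase, after one period. In such a state the electron stays near the nuclei forever. If there are none, then all solutions escape in the time mean~\cite{EV}, and one speaks of complete ionization. Since the electron can absorb any number of photons, every quasi-energy is embedded in the continuous spectrum, and bound states are not expected. The problem is to exclude them at a prescribed amplitude and frequency, where perturbation theory gives no information.

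For weak fields complex scaling turns the eigenvalues of $-\Delta+V$ into resonances~\cite{Yajima,GY,GGS}. The resulting statements on ionization depend on the non-vanishing of perturbation coefficients. M\o ller and Skibsted~\cite{MS} developed the spectral theory at arbitrary amplitude, including exponential decay of non-threshold bound states, but it does not decide whether such states exist. Ionization at every amplitude was proved by Costin, Lebowitz, and Stucchio~\cite{CLS} for a one-dimensional $\delta$-well in a trigonometric polynomial field. Costin, Lebowitz, and Tanveer~\cite{CLT} proved it for one Coulomb centre, with the dipole term in~\eqref{schr} replaced by a radial, compactly supported forcing. Some periodic forcings of model atoms do have bound states~\cite{CCLR}, so the structure of the forcing has to enter any proof.

In this paper we settle the problem for one-electron molecules. We prove the following: 1)~A nonzero monochromatic field leaves no Floquet bound states, for any number, positions, and positive charges of the nuclei; 2)~The same holds for every potential that is harmonic near infinity, has positive total charge, and is at most as singular as the Coulomb potential. We know of no earlier non-perturbative result of this kind for several centres. Such potentials admit neither separation of variables nor global complex dilations, and we use analyticity only outside a ball.

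Our main observation concerns the complex tube over a light cone. On its Hardy space the Laplacian is a \emph{nonnegative} Fourier multiplier, and a Coulomb tail acts as a bounded operator. Hence the Schr\"odinger equation can be solved there for $\Im t>0$, the direction in which it is ill-posed in $L^2(\mathbb R^3)$. We show that a bound state belongs to such a space, up to a weight, for every direction of the axis of the cone. In complex time the oscillating molecule runs off to infinity, and near it the bound state becomes extremely small along almost every vertical line. The interior of the molecule enters only through a Carleman estimate, which bounds the growth between these lines.

Several ingredients have known prototypes. The Phragm\'en-Lindel\"of principle was used to exclude embedded eigenvalues in~\cite{Simon,Balslev}. The idea of applying it in complex time, across narrow sectors, is due to~\cite{CLS}, where the solutions outside the well are explicit. Our derivation of the light cone condition is modelled on the Osterwalder-Schrader derivation of the spectrum condition from Euclidean covariance~\cite{OS}. The iteration in Lemma~\ref{flow} is estimated by Ovsyannikov's method~\cite{Ov}.

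The paper is organized as follows. Section~\ref{s2} introduces the potentials, the fields, and the tubes. Section~\ref{s3} states the main theorem and gives examples. In Section~\ref{s4} we prove exponential decay of bound states, including those at a threshold. In Sections~\ref{s5} and~\ref{s6} we continue them analytically in space and in time. In Section~\ref{s7} we show that they vanish and deduce ionization.

\section{Molecular potentials and admissible fields}\label{s2}

\begin{defn}\label{pot}
We call a real function $V$ on $\mathbb R^3$ a molecular potential if the following conditions hold:
\begin{itemize}
\item[i.] $\|Vf\|_{L^2}\leq C\|f\|_{H^1}$ for all $f\in H^1(\mathbb R^3)$.
\item[ii.] $V$ is harmonic outside some ball and tends to zero at infinity.
\end{itemize}
Then $V=-Z/|y|+O(|y|^{-2})$ and $\nabla V=O(|y|^{-2})$ at infinity. We call $Z$ the total charge.
\end{defn}

A rescaling of space and time preserves this class and the sign of $Z$. We therefore take the period of the field to be $2\pi$.

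\begin{defn}\label{field}
Let $\mathcal E(t)=\sum_{0<|j|\leq N}\mathcal E_je^{-ijt}$, where $\mathcal E_{-j}=\overline{\mathcal E_j}\in\mathbb C^3$ and $\mathcal E_N\neq0$. We call this field admissible if $N=1$ or $\mathcal E_N\cdot\mathcal E_N\neq0$.
\end{defn}

The dot product is always bilinear, so $\mathcal E_N\cdot\mathcal E_N=0$ means that the highest harmonic is circularly polarized.

Let $a(t)=\sum_{0<|j|\leq N}a_je^{-ijt}$ solve $a''=2\mathcal E$. The substitution
$$
\Psi(y,t)=\exp\Bigl(-\frac i2a'(t)\cdot y-\frac i4\int_0^t|a'|^2\Bigr)\phi(y,t)
$$
does not change $|\Psi|$ and transforms~\eqref{schr} into
\begin{equation}\label{vel}
i\partial_t\phi=\bigl(-\Delta+ia'(t)\cdot\nabla+V\bigr)\phi .
\end{equation}
The operators on the right are selfadjoint on $H^2(\mathbb R^3)$ and generate a unitary propagator $U(t)$ with $U(0)=1$, see~\cite[Section X.12]{RS}. This defines the dynamics of~\eqref{schr}. Floquet bound states correspond to eigenvectors of $U(2\pi)$. The function $u(x,t)=\phi(x-a(t),t)$ satisfies
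\begin{equation}\label{kh}
i\partial_tu=-\Delta u+V(x-a(t))u .
\end{equation}

Given a unit vector $\ve\in\mathbb R^3$, we write $x=(x_1,x_\perp)\in\mathbb C^3$ with $x_1=x\cdot\ve$, and set
$$
m(x)=\Re x_1-|\Im x_\perp|,\qquad T=\{x\in\mathbb C^3:m(x)>0\}.
$$
For $m(x)\geq0$ we also set $\langle x\rangle=\bigl((\Re x_1)^2-|\Im x_\perp|^2\bigr)^{1/2}$. Both $m$ and $\langle\cdot\rangle$ are positively homogeneous and superadditive.

The formula
$$
\frac1{|x|}=\frac1{2\pi}\int_{\mathbb R^2}e^{-|p|x_1+ip\cdot x_\perp}\frac{dp}{|p|},\qquad x_1>0,
$$
extends $1/|x|$ analytically to $T$, with the bound $1/m(x)$. For real $x_\perp$ the modulus of the extension is $\prod_\pm\bigl|x_1\pm i|x_\perp|\bigr|^{-1/2}\leq(|x_1|\Re x_1)^{-1/2}$. Outside a ball $V$ is the Newtonian potential of a smooth compactly supported density. Hence there is $R>0$ such that, for every $\ve$, the potential extends to a bounded analytic function on $T+R\ve$, and
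\begin{equation}\label{Vbound}
|V(x)|\leq C(|x_1|\Re x_1)^{-1/2}\quad\text{if }\Re x_1\geq2R\text{ and }x_\perp\text{ is real}.
\end{equation}
The bounds are uniform in $\ve$.

\section{Summary of main results}\label{s3}

\begin{thm}\label{main}
Let $V$ be a molecular potential of total charge $Z$, and let $\mathcal E$ be an admissible field. Then the following assertions hold.
\begin{itemize}
\item[1.] The operator $U(2\pi)$ has no eigenvalue different from $1$. If $Z>0$, then it has no eigenvalues at all.
\item[2.] If $Z>0$, then every solution of~\eqref{schr} with initial value in $L^2(\mathbb R^3)$ satisfies
$$
\lim_{t_1\to\infty}\frac1{t_1}\int_0^{t_1}\!\!\int_{|y|<\rho}|\Psi(y,t)|^2\,dy\,dt=0\quad\text{for all }\rho>0 .
$$
\end{itemize}
\end{thm}

By Hardy's inequality $V=-\sum_jZ_j|y-R_j|^{-1}$ is a molecular potential, with $Z=\sum_jZ_j$. The theorem thus applies to $\mathrm H_2^+$ at every internuclear distance and in every orientation to the field, and to all polyatomic one-electron ions.

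One may add to $V$ the electrostatic potential of any bounded, compactly supported charge density, as well as any real compactly supported function in $L^3$. This covers extended nuclei, frozen cores of finite size, and local pseudopotentials.

Three cases are left open: several interacting electrons, the threshold eigenvalue $1$ for $Z\leq0$, and fields with $N>1$ whose highest harmonic is circularly polarized.

\section{Exponential decay of bound states}\label{s4}

From now until the end of the proof of Proposition~\ref{vanish} we assume that
$$
\phi(t)=U(t)\phi(0),\quad \phi(t+2\pi)=e^{-2\pi i\lambda}\phi(t),\quad \lambda\in\mathbb R,
$$
and that $Z>0$ or $\lambda\notin\mathbb Z$. We put $E_k=\lambda+k$ and expand $\phi=\sum_{k\in\mathbb Z}\phi_ke^{-iE_kt}$. As above, $u(x,t)=\phi(x-a(t),t)$.

\begin{prop}\label{decay}
There is $\delta>0$ such that $e^{\delta|x|}u\in L^2(\mathbb R^3\times(0,2\pi))$.
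\end{prop}

\begin{pf}
We have $V(x-a(t))+Z/|x|=O(|x|^{-2})$. Expand $|x|u$ in spherical harmonics and in the functions $e^{-iE_kt}$. For $r=|x|\geq R_0$ the coefficients $v\in L^2$ satisfy
\begin{equation}\label{ode}
-v''+(\ell r^{-2}-q)v=h,\qquad \sum|h|^2\leq Cr^{-4}\sum|v|^2,
\end{equation}
where $q=E_k+Z/r$, $\ell=l(l+1)$, and the sums run over all coefficients. If $R_0\geq1$ is large, then there is $c>0$ such that for $r\geq R_0$
$$
q\leq-c\ \text{ if }E_k<0;\qquad q\geq c/r\ \text{ and }\ 2E_kr+Z\geq c\ \text{ if }E_k\geq0 .
$$
This is the only place where the alternative $Z>0$ or $\lambda\notin\mathbb Z$ is used.

We claim that for $\beta\geq1/2$ and $\rho\geq C_*\beta$
\begin{equation}\label{mom}
\int_{2\rho}^\infty r^{2\beta}|v|^2\leq C\int_\rho^\infty r^{2\beta+3}|h|^2+C\beta^2(2\rho)^{2\beta+2}\int_\rho^{2\rho}(|v|^2+|h|^2),
\end{equation}
with $C$ and $C_*$ independent of $\beta$, $\rho$, and the coefficient. We may assume that the right hand side is finite.

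Let $E_k<0$. Put $\eta=\chi(r/\rho)\min(r,r_1)^\beta$, where $\chi$ is smooth, vanishes on $(0,1]$, and equals $1$ on $[2,\infty)$. Multiplying~\eqref{ode} by $\eta^2\bar v$ we get
$$
\int(c\eta^2-\eta'^2)|v|^2\leq\int\eta^2|h||v| .
$$
If $C_*$ is large, then $\eta'^2\leq c\eta^2/2$ for $r>2\rho$. Letting $r_1\to\infty$ we obtain~\eqref{mom}.

Let $E_k\geq0$. By the Liouville-Green approximation~\cite[Chapter 6]{Olver}, the homogeneous equation has two solutions asymptotic to $Q^{-1/4}\exp(\pm i\int Q^{1/2})$, where $Q=q-\ell r^{-2}$. Their derivatives are $O(q^{1/4})$, and no nontrivial combination of them is in $L^2$. Hence $v$ is given by variation of constants with integration from $r$ to $\infty$; that expression is $O(r^{-1})$ and so lies in $L^2$. Since $q(r)/q(s)\leq Cs/r$ for $s\geq r$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{tail}
|v'|^2+q|v|^2\leq Cq^{1/2}\Bigl(\int_r^\infty q^{-1/4}|h|\Bigr)^2=o(r^{-2\beta-2}).
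\end{equation}
The constant in~\eqref{tail} may depend on the coefficient. Put $f=r^\beta v$ and
$$
J=r^2|f'|^2+\bigl(r^2q+\beta(\beta+1)-\ell\bigr)|f|^2 .
$$
Then $J\to0$ at infinity by~\eqref{tail}, and~\eqref{ode} yields
$$
\begin{aligned}
J'&=(2+4\beta)r|f'|^2+(2E_kr+Z)|f|^2-2r^{\beta+2}\Re(h\bar f')\\
&\geq c|f|^2-r^{2\beta+3}|h|^2 .
\end{aligned}
$$
Moreover,
$$
-J\leq r^{2\beta+2}\bigl(|v'|^2+(\ell r^{-2}-q)|v|^2\bigr)=r^{2\beta+2}\bigl(\tfrac12(|v|^2)''+\Re(h\bar v)\bigr).
$$
Integrate $J'$ from $r_0$ to $\infty$ and average over $r_0\in(\rho,2\rho)$ with a smooth compactly supported density. Two integrations by parts in the term with $(|v|^2)''$ give~\eqref{mom}.

Summing~\eqref{mom} over all coefficients we find
$$
\iint_{|x|>2\rho}|x|^{2\beta}|u|^2\leq C\iint_{|x|>\rho}|x|^{2\beta-1}|u|^2+C\beta^2(2\rho)^{2\beta+2}\|u\|^2 .
$$
By induction on $2\beta$ all moments of $u$ are finite. Now take $\rho=C_*\beta$ with $C_*$ large. The part of the first integral on the right over $|x|>2\rho$ is absorbed by the left hand side. Therefore $\iint_{|x|>4C_*\beta}|u|^2\leq C\beta^44^{-\beta}$ for all $\beta\geq1/2$, which proves the assertion.
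\qed\end{pf}

\section{Analytic continuation to tubes over light cones}\label{s5}

We first continue $u$ along one axis. All constants in this section are independent of $\ve$. Let $\mathcal H=L^2(\ve^\perp\times(0,2\pi))$.

\begin{prop}\label{half}
There is $X>0$ such that, for every $\ve$, the function $f(\xi)=u(\xi\ve+\cdot\,,\cdot)\in\mathcal H$ extends analytically to the half-plane $\Re\zeta>X$, and
$$
\|f(\zeta)\|\leq C\exp\bigl(-\delta\Re\zeta+|\Im\zeta|^{1/2}\bigr).
$$
\end{prop}

\begin{pf}
Let $\Lambda=-\Delta_\perp-i\partial_t$, with the quasi-periodic boundary condition in $t$. This operator is selfadjoint in $\mathcal H$, and~\eqref{kh} reads
$$
f''=(\Lambda+W(\xi))f ,
$$
where $W(\zeta)$ is multiplication by $V(\zeta\ve+x_\perp-a(t))$. By~\eqref{Vbound} and the Cauchy inequalities, for $\xi\geq X$ and large $X$ we have
\begin{equation}\label{W}
\|W(\xi+i\eta)\|+\|W'(\xi+i\eta)\|\leq C\min\bigl(X^{-1},(X|\eta|)^{-1/2}\bigr).
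\end{equation}
Let $P_-$ and $P_+$ be the spectral projections of $\Lambda$ for $(-\infty,\delta^2/4)$ and $[\delta^2/4,\infty)$, and let $f_\pm=P_\pm f$. Put
$$
\begin{gathered}
K_-(\sigma)=\Lambda^{-1/2}\sinh(\sigma\Lambda^{1/2})P_-,\\
c(\eta)=\cos(\eta\Lambda^{1/2})P_+,\qquad s(\eta)=\Lambda^{-1/2}\sin(\eta\Lambda^{1/2})P_+ .
\end{gathered}
$$
Then $\|K_-(\sigma)\|\leq\sigma e^{\delta\sigma/2}$, $\|K_-'(\sigma)\|\leq e^{\delta\sigma/2}$, $\|c\|\leq1$, and $\|s\|\leq2/\delta$.

By Proposition~\ref{decay}, $e^{\delta\xi}f$ is square integrable. No nonzero solution of $f''=\Lambda f$ in the range of $P_-$ has this property. Hence
\begin{equation}\label{minus}
f_-(\xi)=\int_0^\infty K_-(\sigma)(Wf)(\xi+\sigma)\,d\sigma .
\end{equation}
For $f_+$ we use the interior $H^2$ estimate for $-\partial_\xi^2+\Lambda$, which is uniform for $\Lambda\geq0$. Together these show that $f$ and $f'$ are continuous and $O(e^{-\delta\xi})$. Differentiating the equation once, we get the same for $f''$, and then for $\Lambda f_+$.

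On the half-plane $\xi\geq X$, $\eta\in\mathbb R$, consider the equation $F=F_0+KF$, where $F_0=c(\eta)f_+(\xi)+is(\eta)f_+'(\xi)$ and
$$
KF(\xi,\eta)=\int_0^\infty K_-(\sigma)(WF)(\xi+\sigma,\eta)\,d\sigma-\int_0^\eta s(\eta-\eta')(WF)(\xi,\eta')\,d\eta' .
$$
Here $W$ is evaluated at the complex point corresponding to the arguments of $F$. Equip the continuous functions with the norm $\sup e^{\delta\xi-|\eta|^{1/2}}\|F\|$. Equip the $C^1$ functions with the sum of these norms of $F$, $\partial_\xi F$, and $\partial_\eta F$. By~\eqref{W} and the inequality $\int_0^{\eta}\sigma^{-1/2}e^{\sqrt\sigma}d\sigma\leq2e^{\sqrt\eta}$, the operator $K$ has norm $O(X^{-1/2})$ in both spaces. The function $F_0$ belongs to the second one. For large $X$ there is therefore a solution $F$ of class $C^1$. On the line $\eta=0$ the equation is closed, and $f$ solves it by~\eqref{minus}. Hence $F(\xi,0)=f(\xi)$.

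It remains to show that $DF=0$, where $D=\partial_\xi+i\partial_\eta$. Since $W$ is analytic, $D(WF)=W\,DF$. We have $DF_0=is(\eta)(f_+''-\Lambda f_+)$. An integration by parts in $\eta'$ gives
$$
D(KF)=K(DF)-is(\eta)W(\xi)f(\xi).
$$
As $f_+''-\Lambda f_+=P_+Wf$, we obtain $DF=K(DF)$. Thus $DF=0$.
\qed\end{pf}

We now introduce the Hardy spaces. Let
$$
\Gamma=\{(\kappa,p)\in\mathbb R\times\mathbb R^2:\kappa\geq(\delta^2+|p|^2)^{1/2}\}.
$$
For $v\in\mathbb C^3$ let $\mathsf H_v$ be the space of functions
\begin{equation}\label{FL}
g(x)=\int_\Gamma e^{-\kappa x_1+ip\cdot x_\perp}\mu(\kappa,p)\,d\kappa\,dp,\qquad x\in T+v,
\end{equation}
with finite norm $\|g\|_v=\|e^{-\kappa\Re v_1-p\cdot\Im v_\perp}\mu\|_{L^2(\Gamma)}$. On $\Gamma$ we have $\kappa\Re z_1+p\cdot\Im z_\perp\geq\delta\langle z\rangle$ whenever $m(z)\geq0$. This and the inequality $|p|\leq\kappa$ give
\begin{equation}\label{hardy}
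\begin{aligned}
\|g\|_{v+z}&\leq e^{-\delta\langle z\rangle}\|g\|_v&&\text{if }m(z)\geq0,\\
\|\nabla g\|_{v+\varepsilon\ve}&\leq C\varepsilon^{-1}\|g\|_v&&\text{if }\varepsilon>0,\\
|g(x)|&\leq C\|g\|_v&&\text{if }m(x-v)\geq1 .
\end{aligned}
\end{equation}
The Laplacian multiplies $\mu$ by $\kappa^2-|p|^2\geq0$. Therefore
\begin{equation}\label{contr}
\|e^{i\tau\Delta}g\|_v\leq\|g\|_v,\qquad\Im\tau\geq0 .
\end{equation}

We use the Paley-Wiener theorem for tubes~\cite[Chapter III]{SW}. It says that an analytic function on $T+v$ has uniformly bounded $L^2$ norms on the planes $v+z+(i\mathbb R\times\mathbb R^2)$, $z\in T$, if and only if it has the form~\eqref{FL} with $\Gamma$ replaced by the cone $\kappa\geq|p|$ and with finite norm. Scaling $z$ to infinity shows that $\mu$ is supported in $\Gamma$ if and only if these norms are $O(e^{-\delta\langle z\rangle})$. Consequently
\begin{equation}\label{mult}
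\|bg\|_v\leq\sup_{T+v}|b|\;\|g\|_v
\end{equation}
for every bounded analytic $b$. The same statements hold with one transversal variable and for Hilbert space valued functions.

To compensate for the growth in Proposition~\ref{half} we use the weight
$$
w(x)=M\sum_{j=2,3}\sum_\pm(x_1\pm ix_j)^{1/2},
$$
where $x_2,x_3$ are orthonormal coordinates in $\ve^\perp$ and $M$ is large. On $T$ the radicands have positive real parts, so
$$
cM|x|^{1/2}\leq\Re w\leq CM|x|^{1/2}.
$$
The first and second derivatives of $w$ are bounded on $T+\ve$. By~\eqref{kh} the function $g=e^{-w}u$ satisfies, at real points,
\begin{equation}\label{geq}
\begin{gathered}
\partial_tg=i\Delta g+B(t)g,\\
B(t)=i\bigl(2\nabla w\cdot\nabla+\Delta w+\nabla w\cdot\nabla w-V(x-a(t))\bigr).
\end{gathered}
\end{equation}
For complex $t$, the estimates~\eqref{hardy} and~\eqref{mult} give
\begin{equation}\label{B}
\|B(t)g\|_{v+\varepsilon\ve}\leq C_0(1+\varepsilon^{-1})\|g\|_v\quad\text{if }m(v)\geq1,\ m(v-a(t))\geq R .
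\end{equation}

\begin{prop}\label{tube}
There are $M$ and $X_1\geq1$ such that, for every $\ve$, the function $g=e^{-w}u$ is a bounded continuous function of $t\in\mathbb R$ with values in $\mathsf H_{X_1\ve}$.
\end{prop}

\begin{pf}
Fix a unit vector $\nu\perp\ve$ and put $w_\nu(x)=4\sum_\pm(x\cdot\ve\pm ix\cdot\nu)^{1/2}$. For $|\vartheta|<\pi/4$ let
$$
\ve_\vartheta=\ve\cos\vartheta+\nu\sin\vartheta,\qquad \nu_\vartheta=-\ve\sin\vartheta+\nu\cos\vartheta .
$$
For $\Re\zeta\geq0$ and real $\xi,\xi'$ define
$$
G_\vartheta(\zeta,\xi)=(e^{-w_\nu}u)\bigl(2X\ve+\zeta\ve_\vartheta+\xi\nu_\vartheta+\xi'\,\ve\times\nu,\,t\bigr)
$$
by Proposition~\ref{half}, applied in the direction $\ve_\vartheta$. We regard $G_\vartheta$ as taking values in $L^2(d\xi'dt)$.

The radicands in $w_\nu$ are $z_\pm=2X+e^{\pm i\vartheta}(\zeta\pm i\xi)$. They satisfy $|\arg z_\pm|<3\pi/4$ and
$$
|z_+|+|z_-|\geq|e^{-i\vartheta}z_++e^{i\vartheta}z_-|\geq2|\zeta| .
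$$
Hence $\Re w_\nu\geq2|\zeta|^{1/2}$, and $\|e^{\delta\zeta}G_\vartheta(\zeta,\cdot)\|_{L^2}\leq Ce^{-|\zeta|^{1/2}}$. By the Paley-Wiener theorem for the half-plane,
$$
G_\vartheta(\zeta,\xi)=\iint e^{-\kappa\zeta+ip\xi}\mu_\vartheta(\kappa,p)\,d\kappa\,dp ,
$$
where $\mu_\vartheta$ is bounded in $L^2$ and vanishes for $\kappa<\delta$.

For real $\zeta$ the functions $G_\vartheta$ are rotations of a single function. So $\mu_\vartheta$ is weakly continuous in $\vartheta$, and $\partial_\vartheta G=(\zeta\partial_\xi-\xi\partial_\zeta)G$ in the sense of distributions. The Laplace transform is injective, whence
$$
\partial_\vartheta\mu=i(p\,\partial_\kappa+\kappa\,\partial_p)\mu .
$$
Use the coordinates $(\kappa,p)=(r\cosh\sigma,r\sinh\sigma)$ or $(r\sinh\sigma,r\cosh\sigma)$, with $r\neq0$. In both cases the equation becomes $\partial_\vartheta\mu=i\partial_\sigma\mu$. After pairing with a test function of $r$, the density $\mu$ is thus an analytic function of $\sigma+i\vartheta$ in a strip. It vanishes for $\sigma$ near $0$ in the second system of coordinates. It does so in the first system too, if the test function is supported in $r<\delta$. In these cases it vanishes identically. Hence $\mu_0$ is supported in $\{\kappa\geq(\delta^2+p^2)^{1/2}\}$.

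If $M$ is large, then $e^{w_\nu-w}$ is bounded and analytic on $T$ for all $\nu$. Apply~\eqref{mult} in the two variables $(\zeta,\xi)$. We find that $e^{-w}u$ has a Fourier-Laplace density supported in $\{\kappa\geq(\delta^2+(p\cdot\nu)^2)^{1/2}\}$. As $\nu$ is arbitrary, the support lies in $\Gamma$, and $g\in L^2((0,2\pi);\mathsf H_{2X\ve})$.

We may assume that $2X\geq1+R+\max_{\mathbb R}|a|$. Equation~\eqref{geq} extends to the tube by analyticity. It shows that $\partial_tg\in L^2((0,2\pi);\mathsf H_{X_1\ve})$ with $X_1=2X+1$. Together with quasi-periodicity this proves the assertion.
\qed\end{pf}

\section{Analytic continuation in time}\label{s6}

We now solve~\eqref{geq} for $\Im t>0$. The vertex of the tube is allowed to move, provided that it stays ahead of the molecule.

\begin{lem}\label{flow}
The function $g$ extends to the half-plane $\Im t\geq0$. On each bounded part of it, the extension is continuous with values in $\mathsf H_{Y\ve}$ for large $Y$, and analytic in the interior.

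Let $t_0\in\mathbb R$, and let $v:[0,s]\to\mathbb C^3$ be a $C^1$ path such that
$$
m(v(0)-X_1\ve)\geq0,\qquad m(\dot v(s'))\geq0,\qquad m\bigl(v(s')-a(t_0+is')\bigr)\geq R
$$
for $0\leq s'\leq s$. Then
\begin{equation}\label{flowest}
\|g(t_0+is)\|_{v(s)+C_1s\ve}\leq C\exp\Bigl(C_1s-\delta\int_0^s\langle\dot v\rangle\,ds'\Bigr),
\end{equation}
where $C$ and $C_1$ do not depend on $\ve$, $t_0$, $s$, or the path.
\end{lem}

\begin{pf}
For $\Im\tau\geq0$ consider the series
\begin{equation}\label{dyson}
\begin{aligned}
\sum_{j\geq0}\tau^j\int_{0<\sigma_1<\dots<\sigma_j<1}&e^{i(1-\sigma_j)\tau\Delta}B(t_0+\sigma_j\tau)\,e^{i(\sigma_j-\sigma_{j-1})\tau\Delta}\cdots\\
&\cdots B(t_0+\sigma_1\tau)\,e^{i\sigma_1\tau\Delta}g(t_0)\,d\sigma .
\end{aligned}
\end{equation}
Let $v(\sigma)$, $0\leq\sigma\leq1$, satisfy the three conditions of the lemma, with $a(t_0+\sigma\tau)$ in the last one. Put $L=C_1|\tau|$, where $C_1=12C_0$.

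In the $j$-th term we estimate the $l$-th factor $B$ by~\eqref{B}, from the vertex $v(\sigma_l)+(l-1)L\ve/j$ to the vertex $v(\sigma_l)+lL\ve/j$. Between these factors we use~\eqref{contr} and the first estimate in~\eqref{hardy}. By superadditivity of $\langle\cdot\rangle$, the gains from~\eqref{hardy} multiply to at most $\exp(-\delta\int\langle\dot v\rangle)$. Apart from this factor and $\|g(t_0)\|_{X_1\ve}$, the norm of the term in $\mathsf H_{v(1)+L\ve}$ is at most
$$
\frac{(C_0|\tau|)^j}{j!}\Bigl(1+\frac jL\Bigr)^j\leq\frac{(2C_0|\tau|)^j}{j!}+2^{-j}.
$$
So the series converges and obeys the bound in~\eqref{flowest}.

For bounded $\tau$ we may take the constant path $v=Y\ve$ with $Y$ large. The convergence is then uniform, and the sum is continuous in $\tau$ and analytic for $\Im\tau>0$. For real $\tau$ the sum equals $g(t_0+\tau)$. Indeed,~\eqref{dyson} arises by iterating Duhamel's formula for~\eqref{geq}, and the remainder tends to zero by the same estimate. Thus~\eqref{dyson} is a continuation of $g$, and by uniqueness it does not depend on $t_0$. Taking $\tau=is$ completes the proof.
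\qed\end{pf}

To pass from the far region to the interior of the molecule we use a classical Carleman inequality. Put $\|f\|_\tau^2=\int e^{\tau|y|^2}(|f|^2+|\nabla f|^2)\,dy$.

\begin{lem}\label{carl}
There are $C$ and $\tau_0$ such that
$$
\tau\|f\|_\tau^2\leq C\int e^{\tau|y|^2}|(-\Delta+V-E)f|^2\,dy
$$
for all $\tau\geq\tau_0$, $E\in\mathbb R$, and compactly supported $f\in H^2(\mathbb R^3)$.
\end{lem}

\begin{pf}
Let $h=e^{\tau|y|^2/2}f$. Then $e^{\tau|y|^2/2}(-\Delta-E)f=(A_1+A_2)h$, where $A_1=-\Delta-\tau^2|y|^2-E$ is symmetric and $A_2=\tau(2y\cdot\nabla+3)$ is skew-symmetric. For smooth $h$, and then by density, we get
$$
\|(A_1+A_2)h\|^2\geq([A_1,A_2]h,h)=4\tau\bigl(\|\nabla h\|^2+\tau^2\|yh\|^2\bigr).
$$
The last bracket dominates $3\tau\|h\|^2$. It therefore also dominates $c\|f\|_\tau^2$ and, by Definition~\ref{pot}.i, $c\|Vh\|^2$. For large $\tau$ the potential is absorbed.
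\qed\end{pf}

By~\eqref{vel} the Fourier coefficients of $\phi$ satisfy
\begin{equation}\label{modes}
(-\Delta+V-E_k)\phi_k=-\sum_{0<|j|\leq N}j\,a_j\cdot\nabla\phi_{k-j}.
\end{equation}
By duality $V$ maps $L^2$ to $H^{-1}$. Hence $\|\phi_k\|_{H^1}\leq C(1+|k|)$, and then $\phi_k\in H^2$.

\begin{prop}\label{order}
The function $\phi(t)$ extends continuously to $\Im t\geq0$, and analytically to $\Im t>0$, with values in $L^2_{loc}$. For $s\geq1$ we have
$$
\|\phi(t)\|_{L^2(|y|<e^{Ns})}\leq\exp(Ce^{4Ns}),\qquad0\leq\Im t\leq s .
$$
\end{prop}

\begin{pf}
In the strip $0\leq\Im t\leq s$ we have $|a(t)|\leq Ce^{Ns}$. So Lemma~\ref{flow} applies to a constant path $v=Y\ve$ with $Y\leq Ce^{Ns}$. Let $\rho=C_2e^{Ns}$ with $C_2\geq1$ large. Given a real $y$ with $\rho\leq|y|\leq2\rho$, take $\ve=y/|y|$. The formula
\begin{equation}\label{rep}
\phi(y,t)=e^{w(y+a(t))}g(y+a(t),t)
\end{equation}
continues $\phi(y,\cdot)$ and $\nabla\phi(y,\cdot)$ to the strip. By~\eqref{hardy} and~\eqref{flowest} they are bounded there by $e^{C\rho}$. Parseval's identity on the line $\Im t=s$ gives
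\begin{equation}\label{shell}
\sum_ke^{2sE_k}\bigl(|\phi_k(y)|^2+|\nabla\phi_k(y)|^2\bigr)\leq e^{C\rho},\qquad\rho\leq|y|\leq2\rho .
\end{equation}

Let $\chi$ be a smooth cutoff function with bounded derivatives, equal to $1$ for $|y|\leq\rho$ and to $0$ for $|y|\geq2\rho$. Put $\gamma_k=\exp\bigl(s(E_{k_0}-|k-k_0|)\bigr)$. Then $\gamma_k\leq e^{sE_k}$, with equality for $k\leq k_0$, and $\gamma_k\leq e^{Ns}\gamma_{k-j}$ for $|j|\leq N$. The sum $\Sigma=\sum_k\gamma_k^2\|\chi\phi_k\|_\tau^2$ is finite.

Apply Lemma~\ref{carl} to $\chi\phi_k$, multiply by $\gamma_k^2$, and sum. The terms with derivatives of $\chi$ are controlled by~\eqref{shell}, so~\eqref{modes} yields
$$
\tau\Sigma\leq Ce^{2Ns}\Sigma+\exp(4\tau\rho^2+C\rho).
$$
Take $\tau=C_3e^{2Ns}$ with $C_3$ large, and let $k_0\to\infty$. We obtain
$$
\sum_ke^{2sE_k}\|\phi_k\|^2_{L^2(|y|<\rho)}\leq\exp(Ce^{4Ns}).
$$
With $s+1$ in place of $s$, this shows that the part of the Fourier series of $\phi$ with $E_k\geq0$ is entire and satisfies the required bound. The remaining part is continuous on $\mathbb R$ and has only frequencies $E_k<0$. It extends to the upper half-plane and is bounded there by its maximum on $\mathbb R$.
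\qed\end{pf}

\section{Absence of bound states and complete ionization}\label{s7}

After a shift of time we may assume that $a_N\cdot a_N\geq0$. Then
$$
a_N=\alpha\,\ve_*+i\beta\,\vn,\qquad\alpha\geq\beta\geq0,\quad\alpha>0,
$$
where $\ve_*$ and $\vn$ are orthogonal real unit vectors. By Definition~\ref{field}, $\alpha>\beta$ if $N>1$. We will observe $\phi$ far from the molecule in the direction $\vn$. The next lemma shows that such points lie in a suitable tube for almost every phase of the field.

\begin{lem}\label{geom}
Let $\cos Nt_*\neq0$. There are a unit vector $\ve$ with $\ve\cdot\vn>0$, an open interval $I\ni t_*$, and constants $c,C>0$ such that $b=ia'(t_0+is)$ satisfies
$$
m(b)\geq-C,\qquad\Re b\cdot\ve\geq ce^{Ns}-C,\qquad t_0\in I,\ s\geq0 .
$$
\end{lem}

\begin{pf}
We have $b=Ne^{Ns}b_0+O(e^{(N-1)s})$, where $b_0=e^{-i\theta}a_N$ and $\theta=Nt_0$. Take $\ve=\pm\ve_*\cos\varepsilon+\vn\sin\varepsilon$, with the sign of $\cos Nt_*$. Put $P=|\cos\theta|\cos\varepsilon$ and $Q=\sin\theta\sin\varepsilon$. If $\varepsilon>0$ and $I$ are small, then $P\geq c>0$ and $P\geq2|Q|$ on $I$. A direct computation gives
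$$
\Re b_0\cdot\ve=\alpha P+\beta Q\geq\alpha P/2,\qquad|\Im(b_0)_\perp|=|\beta P+\alpha Q| .
$$
Therefore
$$
m(b_0)=\min_\pm(\alpha\pm\beta)(P\pm Q)\geq(\alpha-\beta)P/2 .
$$
If $N>1$, then the leading term of $m(b)$ is positive and dominates the remainder. If $N=1$, then it is nonnegative and the remainder is bounded.
\qed\end{pf}

Fix a smooth function $\chi$ supported in the unit ball, and put
$$
\Phi(\rho,t)=\int\phi(y+\rho\vn,t)\chi(y)\,dy,\qquad\rho>0,\ \Im t\geq0 .
$$
This function is defined by Proposition~\ref{order} and is analytic in $t$.

\begin{lem}\label{lines}
Let $\cos Nt_*\neq0$. For every sufficiently large $L$ there is $C$ such that
$$
\log|\Phi(LH,t_*+is)|\leq C\sqrt H-e^{Ns/2},\qquad H\geq1,\ 0\leq s\leq H .
$$
\end{lem}

\begin{pf}
Take $\ve$ and $I$ from Lemma~\ref{geom}. For $t_0\in I$ we apply Lemma~\ref{flow} to the path
$$
v(s)=a(t_0+is)+(X_2+Ks)\ve,\qquad X_2=X_1+R+\max_{\mathbb R}|a| .
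$$
If $K$ is large, then $m(\dot v)\geq K/2$ and $\Re\dot v\cdot\ve\geq ce^{Ns}$. Hence $\langle\dot v\rangle\geq(cK/2)^{1/2}e^{Ns/2}$.

Let $Y=X_2+(K+C_1)H$. For $t=t_0+is$ in the rectangle $I+i[0,H]$, the right hand side $G(y,t)$ of~\eqref{rep} is then analytic in the tube $m(y)>Y$. By~\eqref{hardy} and~\eqref{flowest}, for $m(y)\geq Y+1$ we have
$$
\log|G(y,t)|\leq C|y|^{1/2}+Ce^{Ns/2}-c'\sqrt K\,(e^{Ns/2}-1),
$$
where $C$ and $c'>0$ do not depend on $K$. Fix $K$ so large that the right hand side is at most $C'+C|y|^{1/2}-e^{Ns/2}$.

We must identify $G$ with the continuation of $\phi$ from Proposition~\ref{order}. When $m(y)$ is very large, Lemma~\ref{flow} shows that $G(y,\cdot)$ is continuous in the rectangle and analytic inside it. Since $G$ is locally bounded, the theorems of Vitali and Morera extend this property to all $y$ with $m(y)>Y+1$. For real $t$ and $y$ we have $G=\phi$. By uniqueness of analytic continuation in $t$,
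$$
\Phi(\rho,t)=\int G(y+\rho\vn,t)\chi(y)\,dy\qquad\text{if }\rho\,\vn\cdot\ve>Y+2 .
$$
As $\vn\cdot\ve>0$, this condition holds for $\rho=LH$ with $L$ large and all $H\geq1$. The assertion follows.
\qed\end{pf}

\begin{prop}\label{vanish}
Under the assumptions of Section~\ref{s4} we have $\phi=0$.
\end{prop}

\begin{pf}
Choose points $t_1<\dots<t_J=t_1+2\pi$ with $\cos Nt_j\neq0$ and $t_{j+1}-t_j\leq\pi/(10N)$. Fix $L$ such that Lemma~\ref{lines} holds for all of them.

Let $H$ be large, and consider the subharmonic function $\log|\Phi(LH,\cdot)|$ on the rectangle $[t_j,t_{j+1}]+i[0,H]$. On the bottom side it is bounded above by a constant. On the top side it is at most $Ce^{4NH}$, by Proposition~\ref{order}. On the vertical sides it obeys Lemma~\ref{lines}. Seen from a point at height $H/2$, the top side has harmonic measure at most $Ce^{-5NH}$. The parts of the vertical sides above height $H/4$ have harmonic measure at least $1/2$. Therefore
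$$
\log|\Phi(LH,t+iH/2)|\leq C\sqrt H-\tfrac12e^{NH/8},\qquad t_1\leq t\leq t_1+2\pi .
$$

Let $\Phi_k(\rho)=\int\phi_k(y+\rho\vn)\chi(y)\,dy$. We may compute this Fourier coefficient on the line $\Im t=H/2$, where $H=\rho/L$. For each fixed $k$ and large $\rho$ this gives
\begin{equation}\label{double}
|\Phi_k(\rho)|\leq\exp\bigl(-\tfrac14e^{N\rho/(8L)}\bigr).
\end{equation}
On the other hand,
$$
\Phi_k(\rho)=\frac1{2\pi}\int_0^{2\pi}e^{iE_kt}\int u(x+\rho\vn,t)\chi(x-a(t))\,dx\,dt .
$$
By Proposition~\ref{half} in the direction $\vn$, the function $e^{-2\sqrt\rho}\,\Phi_k(\rho)$ extends to a bounded analytic function in a right half-plane that does not depend on $k$ or $\chi$. By~\eqref{double} it decays faster than any exponential along the real axis. The Phragm\'en-Lindel\"of principle implies that it vanishes.

Since $\chi$ is arbitrary, all $\phi_k$ vanish on an open half-cylinder in the direction $\vn$. By Proposition~\ref{tube}, applied in all directions, they are real analytic outside a fixed ball. The exterior of a ball is connected, so all $\phi_k$ are supported in this ball. Now Lemma~\ref{carl} and~\eqref{modes} give
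$$
\tau\sum_ke^{-|k|}\|\phi_k\|_\tau^2\leq C\sum_ke^{-|k|}\|\phi_k\|_\tau^2<\infty
$$
for all $\tau\geq\tau_0$. Taking $\tau>C$ we conclude that $\phi=0$.
\qed\end{pf}

\begin{pf*}{Proof of Theorem~\ref{main}.}
The first assertion is Proposition~\ref{vanish}. The second follows from it by the argument of~\cite{EV}, which we recall. Let $\mathbf 1_\rho$ be the indicator function of the ball $|y|<\rho$. We first check that
$$
\mathcal K=\int_0^{2\pi}U(t)^*\mathbf 1_\rho U(t)\,dt
$$
is compact. It suffices to show that the solution operator of~\eqref{kh} is compact from $L^2$ to $L^2((0,2\pi);L^2_{loc})$.

Suppose that $V$ is bounded. The free evolution maps $L^2$ to $L^2((0,2\pi);H^{1/2}_{loc})$, see~\cite{CS}, and by Duhamel's formula so does the solution operator. Since $\partial_tu$ is bounded in $H^{-2}$, compactness follows from the Aubin-Lions lemma.

In general, the truncations $V_j=V\mathbf 1_{\{|V|\leq j\}}$ satisfy $\|V-V_j\|_{L^2}\to0$. The Strichartz estimates in $L^{8/3}_tL^4_x$, see~\cite{Yajima2}, show that the corresponding solution operators converge in norm from $L^2$ to $C([0,2\pi];L^2)$. Thus $\mathcal K$ is compact.

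If $Z>0$, then $U(2\pi)$ has no eigenvalues. Wiener's theorem then gives
$$
\frac1J\sum_{j=0}^{J-1}\bigl(\mathcal KU(2\pi)^j\phi(0),U(2\pi)^j\phi(0)\bigr)\to0\quad\text{as }J\to\infty
$$
for every $\phi(0)\in L^2$. Since $U(t+2\pi j)=U(t)U(2\pi)^j$ and $|\Psi|=|\phi|$, this is the second assertion.
\qed\end{pf*}

\end{document}
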